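\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\arabic*)}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\newcommand{\aut}[1]{\mathrm{aut}_1(#1)}
\newcommand{\K}{{\mathbb K}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\rad}{{\mathfrak r}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[Halperin's conjecture]{Halperin's conjecture and derivations of Artinian complete intersections}
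\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Halperin conjectured that the rational Serre spectral sequence of an orientable fibration collapses whenever the fibre is an elliptic space with positive Euler characteristic. We prove the conjecture. More generally, let $A$ be a positively graded Artinian complete intersection over a field whose characteristic is zero or greater than the length of $A$. We show that $A$ has no nonzero derivation of negative degree and no nonzero nilpotent derivation of degree zero. Yau's conjecture on derivations of moduli algebras follows. For every finite elliptic complex $X$ with positive Euler characteristic, we also determine the rational homotopy type of $B\aut X$ and show that the group of self-homotopy equivalences of $X$ is virtually abelian.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

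Let $M$ be a simply-connected closed manifold and $\aut M$ the identity component of its monoid of self-homotopy equivalences. In \cite{KNWY}, Kuribayashi, Naito, Wakatsuki and Yamaguchi construct a Cartan calculus in which $\pi_*(\aut M)\otimes\Q$ acts on the cohomology of the free loop space $LM$ by Lie derivatives $L_\theta$ and contractions $e_\theta$. Under Sullivan's isomorphism, these operators come from derivations of the minimal model of $M$. The Lie derivatives preserve the summand $H^*(M;\Q)$. There they restrict to the classical action, which gives the Wang derivations of fibrations over spheres with fibre $M$. The examples in \cite[Section 5]{KNWY} show that the classical action can be faithful and that it can be zero. For one class of spaces, it has been expected since 1976 that the action is always zero. The purpose of this article is to prove this.

To state the result, we recall that a simply-connected space $X$ is \emph{elliptic} if $H^*(X;\Q)$ and $\pi_*(X)\otimes\Q$ are finite dimensional. An elliptic space with positive Euler characteristic is called an \emph{$F_0$-space}. Examples include even spheres, complex projective spaces, and simply-connected homogeneous spaces and biquotients of compact Lie groups of equal rank. The following statement is Halperin's conjecture; see \cite[Section 39]{FHT}.

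\begin{thm}\label{thm:Halperin}
Let $X\to E\to B$ be a fibration over a path-connected space. Suppose that $X$ is an $F_0$-space and that $\pi_1(B)$ acts trivially on $H^*(X;\Q)$. Then the rational Serre spectral sequence collapses at the $E_2$-term. In particular, $H^*(E;\Q)\to H^*(X;\Q)$ is surjective, and
\[
H^*(E;\Q)\cong H^*(B;\Q)\otimes H^*(X;\Q)
\]
as $H^*(B;\Q)$-modules.
\end{thm}

By a theorem of Halperin \cite{Hal}, the rational cohomology of an $F_0$-space is a \emph{graded Artinian complete intersection}. This means a finite dimensional algebra of the form
\[
A=\K[x_1,\dots,x_n]/(f_1,\dots,f_n),
\]
where the $x_i$ have positive degrees and the $f_j$ are homogeneous of positive degree. Meier \cite{Meier} showed that the conjecture holds for $X$ if and only if $H^*(X;\Q)$ has no nonzero derivation of negative degree. Our main algebraic result gives this vanishing, together with extensions to degree zero and to positive characteristic.

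\begin{thm}\label{thm:main}
Let $A$ be a graded Artinian complete intersection over a field $\K$ whose characteristic is zero or greater than $\dim_\K A$.
\begin{enumerate}
\item Every derivation of $A$ of negative degree is zero.
\item Every nilpotent derivation of $A$ of degree zero is zero.
\end{enumerate}
\end{thm}

\begin{rem}
The bound on the characteristic is sharp, as $d/dx$ on $\F_p[x]/(x^p)$ shows. The bound on the degree is also sharp: the derivation $x^2\,d/dx$ on $\K[x]/(x^3)$ is nilpotent and nonzero. Section \ref{sect:examples} contains topological versions of such examples.
\end{rem}

We comment on earlier work. Halperin's conjecture was proved for $n\leq 2$ by Thomas \cite{Thomas} and for $n=3$ by Lupton \cite{Lupton}; see also \cite{Chen}. Shiga and Tezuka \cite{ST} proved it for homogeneous spaces, and Kennard and Wu \cite{KW} in formal dimension at most $20$. It was also known under a hard Lefschetz hypothesis \cite{Blanchard}, under a reducedness hypothesis on the relations \cite{PP}, and when the degrees of the relations are very large compared with those of the generators \cite{CYZ}. Markl \cite{Markl} showed that it passes from the fibre and base of a fibration to the total space. In the direction of Theorem \ref{thm:main} (2), Perepechko \cite{Per} proved that the identity component of the automorphism group of a local Artinian complete intersection in characteristic zero is solvable. For the standard grading and relations of a single degree, related rigidity results are due to Fedorchuk and Isaev \cite{FI}.

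Theorem \ref{thm:main} (1) also contains Yau's conjecture from singularity theory, for which we refer to \cite{CYZ}; see Corollary \ref{cor:Yau}. The two parts of the theorem together describe the self-equivalences of an $F_0$-space. We write $\cE(X)$ for the group of homotopy classes of self-homotopy equivalences of $X$.

\begin{thm}\label{thm:aut}
Let $X$ be a finite complex which is an $F_0$-space, with rational Betti numbers $b_i$. Let $w_1,\dots,w_n$ and $d_1-1,\dots,d_n-1$ be the degrees of the elements of homogeneous bases of $\pi_{\mathrm{even}}(X)\otimes\Q$ and $\pi_{\mathrm{odd}}(X)\otimes\Q$, respectively. For $k\geq 1$, put
\[
\nu_k=\sum_{j=1}^n b_{d_j-2k}-\sum_{i=1}^n b_{w_i-2k}.
\]
\begin{enumerate}
\item There is a rational homotopy equivalence
\[
B\aut X\simeq_\Q\prod_{k\geq 1}K(\Q^{\nu_k},2k).
\]
\item The group $\cE(X_\Q)$ is the group of rational points of a linear algebraic group whose identity component is a torus of dimension at most $n$.
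\item The group $\cE(X)$ is virtually abelian. Its subgroup acting trivially on $\pi_{\mathrm{even}}(X)\otimes\Q$ is finite.
\end{enumerate}
\end{thm}

In particular, the rational homotopy type of $B\aut X$ depends only on the ranks of the homotopy groups of $X$. Finiteness questions of the kind answered in (3) were studied by Arkowitz and Lupton \cite{AL}.

We outline the proof of Theorem \ref{thm:main}. Order the relations by degree and let $Z_j$ be the scheme defined by $f_1,\dots,f_j$. A derivation of negative degree lifts to a vector field $\theta$ with $\theta(f_j)\in(f_1,\dots,f_{j-1})$. One would like to restrict $\theta$ to $Z_1,Z_2,\dots$ in turn. The difficulty is that these schemes may be very singular and non-reduced, and $\theta$ may be visible only in their nilpotent structure. We pass to characteristic $p$ and allow $\theta$ to have coefficients in the ring of $q$-th roots of polynomials, where $q$ is a large power of $p$. The powers of $f_j^{1/q}$ then define a filtration whose quotients are Cohen--Macaulay modules over the \emph{reduced} scheme $(Z_j)_{\mathrm{red}}$. Tame ramification forces the leading term of $\theta$ to be tangent to this reduced scheme, so induction applies to it. The ordering of the relations ensures that the resulting correction terms preserve the hypotheses. Reduction modulo $p$ and the use of the Frobenius map on systems of parameters are methods of Peskine--Szpiro \cite{PS} and Hochster--Huneke \cite{HH}, but we need no theorem of tight closure theory.

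The plan of the article is as follows. Section \ref{sect:prelim} fixes notation and recalls the models of $F_0$-spaces. Section \ref{sect:alg} proves Theorem \ref{thm:main}. In Section \ref{sect:geom}, we deduce Theorems \ref{thm:Halperin} and \ref{thm:aut} and return to the Cartan calculus on the free loop space. Section \ref{sect:examples} gives computations and examples which show the roles of the hypotheses.

\section{Preliminaries}\label{sect:prelim}

Let $P=\K[x_1,\dots,x_n]$ be a polynomial ring, graded by positive integers $w_i=\deg x_i$, and put $\m=(x_1,\dots,x_n)$. No Koszul signs are used in this section or the next, except in Sullivan models. Degrees are written as superscripts.

We use the following standard consequence of the Cohen--Macaulay property of polynomial rings; see \cite[Chapter 2]{BH}.

\begin{lem}\label{lem:free}
Let $u_1,\dots,u_n\in\m$ be homogeneous elements for which $P/(u_1,\dots,u_n)$ has finite dimension $r$. Then the $u_j$ are algebraically independent, and $P$ is a free $\K[u_1,\dots,u_n]$-module of rank $r$.
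\end{lem}

Let $A=P/I$ be a graded Artinian complete intersection, where $I=(f_1,\dots,f_n)$. We put $d_j=\deg f_j$ and $r=\dim_\K A$. If some $f_j$ has a nonzero linear term, we can eliminate one variable and one relation. We therefore always assume that
\begin{equation}\label{eq:minimal}
f_1,\dots,f_n\in\m^2\qquad\text{and}\qquad d_1\leq d_2\leq\dots\leq d_n.
\end{equation}
It follows that
\begin{equation}\label{eq:variables}
\text{a variable $x_i$ with $w_i\geq d_j$ does not occur in $f_1,\dots,f_j$.}
\end{equation}
For $0\leq j\leq n$, let
\[
\rad_j=\sqrt{(f_1,\dots,f_j)}\subset P.
\]
Thus $\rad_0=0$ and $\rad_n=\m$. Taking radicals commutes with adjoining variables. Hence, by \eqref{eq:variables}, the ideal $\rad_j$ for $j\geq 1$ is generated by polynomials in the variables of degree less than $d_j$.

For a $\Q$-graded $P$-module $N$, we denote by $\Der(P,N)$ the module of $\K$-linear derivations $P\to N$. The map $\theta\mapsto(\theta(x_1),\dots,\theta(x_n))$ identifies it with the direct sum of $n$ copies of $N$. A derivation $\theta$ has degree $e$ if $\theta(x_i)\in N^{w_i+e}$ for every $i$. We write $\Omega_C$ for the module of K\"ahler differentials of a $\K$-algebra $C$ over $\K$.

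Finally, let $X$ be an $F_0$-space. By \cite{Hal} (see also \cite[Section 32]{FHT}), the algebra $A=H^*(X;\Q)$ has a presentation as above with all $w_i$ even, and the minimal Sullivan model of $X$ is
\begin{equation}\label{eq:model}
(\wedge V,d)=(\wedge(x_1,\dots,x_n,y_1,\dots,y_n),d),\qquad dx_i=0,\quad dy_j=f_j.
\end{equation}
The map $(\wedge V,d)\to(A,0)$ which sends $x_i$ to its class and $y_j$ to zero is a quasi-isomorphism. The notation $w_i$, $d_j$ thus agrees with that in Theorem \ref{thm:aut}.

\section{Derivations of non-positive degree}\label{sect:alg}

\subsection{Triangular derivations}

Both parts of Theorem \ref{thm:main} follow from one statement about the polynomial ring.

\begin{thm}\label{thm:triangular}
Assume \eqref{eq:minimal}, and suppose that the characteristic of $\K$ is zero or greater than $r$. Let $\theta$ be a homogeneous derivation of $P$ of degree at most zero such that
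\begin{equation}\label{eq:triangular}
\theta(f_j)\in(f_1,\dots,f_{j-1})\qquad\text{for } 1\leq j\leq n.
\end{equation}
Then $\theta(x_i)\in I$ for every $i$.
\end{thm}

For $j=1$, condition \eqref{eq:triangular} means that $\theta(f_1)=0$.

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:triangular}]
Let $\delta$ be a homogeneous derivation of $A$. By lifting the elements $\delta(x_i)$, we obtain a derivation $\theta$ of $P$ of the same degree which preserves $I$ and induces $\delta$. It suffices to arrange \eqref{eq:triangular}.

(1) If the degree is negative, then $\theta(f_j)$ is an element of $I$ of degree less than $d_j$. It therefore lies in the ideal generated by the $f_l$ with $d_l<d_j$, and \eqref{eq:triangular} holds.

(2) Suppose that $\delta$ is nilpotent of degree zero. Then $\theta$ preserves $\m$. Since $I\subset\m^2$, it acts nilpotently on $\m/\m^2$, and hence on each $\m^s/\m^{s+1}$. Consequently $\theta$ is nilpotent on each graded piece $P^d$, and so on $(I/\m I)^d$. The relations of degree $d$ form a basis of the latter space. After a linear change of the relations in each degree, we have
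\[
\theta(f_j)\in\sum_{l<j}\K f_l+(\m I)^{d_j}.
\]
The space $(\m I)^{d_j}$ lies in the ideal generated by the $f_l$ with $d_l<d_j$. This gives \eqref{eq:triangular}.
\end{proof}

We prove Theorem \ref{thm:triangular} in the next three subsections. In Sections \ref{sect:tame} and \ref{sect:roots}, the field $\K$ is perfect of characteristic $p>r$.

\subsection{A consequence of tame ramification}\label{sect:tame}

The following proposition is the only place where the inequality $p>r$ is used. Informally, it says that if a function vanishes where $f_j=0$, then so do its derivatives in the directions in which $f_j$ is constant.

\begin{prop}\label{prop:tame}
Let $1\leq j\leq n$ and $g\in\rad_j$. There exist an integer $s\geq 0$, an element $c\in\K[f_j,\dots,f_n]$ which is not divisible by $f_j$ in that ring, and polynomials $\alpha,\beta_{j+1},\dots,\beta_n\in P$ such that
\begin{equation}\label{eq:differential}
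c\,f_j^{s}\,dg=\alpha\,df_j+\sum_{l>j}\beta_l\,df_l\qquad\text{in }\Omega_{P/\rad_{j-1}}
\end{equation}
and, for every $l>j$ and all sufficiently large integers $m$,
\begin{equation}\label{eq:small}
\beta_l^{\,m}\in(f_1,\dots,f_{j-1},f_j^{\,sm+1}).
\end{equation}
\end{prop}

\begin{proof}
We put
\[
f=f_j,\quad Q=\K[f_j,\dots,f_n],\quad R=P/(f_1,\dots,f_{j-1}),\quad C=P/\rad_{j-1}.
\]
By Lemma \ref{lem:free}, the ring $R$ is a free $Q$-module of rank $r$, and $C$ is its reduced quotient. Let $F$ be the fraction field of $Q$ and $\kappa=\K(f_{j+1},\dots,f_n)$. Then $F=\kappa(f)\subset\kappa((f))$, and the valuation ring of the $f$-adic order on $F$ is $\cO=Q_{(f)}$. We indicate extension of scalars from $Q$ by a subscript.

The $F$-algebra $C_F$ is reduced of dimension at most $r<p$. It is therefore a product of separable field extensions of $F$. Hence $\Omega_{C_F}$ is free on $df_j,\dots,df_n$, and
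\begin{equation}\label{eq:dg}
dg=\sum_{l\geq j}D_l(g)\,df_l\qquad\text{in }\Omega_{C_F},
\end{equation}
where $D_l$ is the unique extension of $\partial/\partial f_l$ from $F$ to $C_F$.

Each factor of $C_F$ is generated by a root of a polynomial of degree less than $p$. The splitting field of these polynomials over $\kappa((f))$ has degree prime to $p$, so it is tamely ramified, with separable residue extension. By the structure of such extensions \cite[Chapter II, \S 7]{Neukirch}, it embeds in a field
\[
K=\kappa'((f^{1/a})),
\]
where $\kappa'/\kappa$ is finite and separable and $a$ is prime to $p$. Thus $C_F\otimes_FK$ is a product of copies of $K$, indexed by the $F$-algebra maps $\tau\colon C_F\to K$.

Fix $l>j$. The derivation $\partial/\partial f_l$ of $\kappa$ extends to $\kappa'$. We extend it to a derivation $D'_l$ of $K$ by applying it to the coefficients of Laurent series. Then $D'_l$ does not decrease the order, and it restricts to $\partial/\partial f_l$ on $F$. By separability, $\tau\circ D_l=D'_l\circ\tau$ for each $\tau$. Elements of $\tau(C)$ are integral over $Q$, so they have non-negative order. Since a power of $g$ lies in $fC$, the element $\tau(g)$ has positive order. We conclude that
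\begin{equation}\label{eq:order}
\tau(D_l(g))\text{ has positive order for every $\tau$ and every $l>j$.}
\end{equation}

As $\Omega_{C_F}=(\Omega_C)_F$, we can clear denominators in \eqref{eq:dg}. We obtain a nonzero element $u\in Q$ and polynomials $\alpha$, $\beta_l$ such that $\beta_l=uD_l(g)$ in $C_F$ and
\[
u\,dg=\alpha\,df_j+\sum_{l>j}\beta_l\,df_l\qquad\text{in }\Omega_C.
\]
Write $u=cf^s$ with $c\in Q\setminus fQ$. This gives \eqref{eq:differential}.

To prove \eqref{eq:small}, put $b=\beta_l/f^s\in R_F$. Its image in the reduced quotient $C_F$ is $cD_l(g)$. Hence the eigenvalues of multiplication by $b$ on the $r$-dimensional space $R_F$ are the elements $\tau(cD_l(g))$. By \eqref{eq:order}, all non-leading coefficients of its characteristic polynomial lie in $f\cO$. The Cayley--Hamilton theorem now shows that $b^r\in f\,\cO[b]$ and that $\cO[b]$ is spanned over $\cO$ by $1,b,\dots,b^{r-1}$. Therefore
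\[
b^m\in f^{\lfloor m/r\rfloor}\,\cO[b]\subset f^{\lfloor m/r\rfloor-s(r-1)}R_\cO .
\]
For all large $m$, it follows that $\beta_l^{\,m}\in f^{sm+1}R_\cO\cap R$. This intersection equals $f^{sm+1}R$, because $R$ is free over $Q$ and $f$ is a prime element of $Q$.
\end{proof}

\subsection{Roots of the relations}\label{sect:roots}

For each $j\geq1$, choose a finite generating set $G_j$ of $\rad_j$, and apply Proposition \ref{prop:tame} to each of its elements. We fix a power $q$ of $p$ so large that, for every $j$ and every $g\in G_j$,
\begin{itemize}
\item $g^q\in(f_1,\dots,f_j)$, and
\item the relations \eqref{eq:small} associated with $g$ hold for $m=q$.
\end{itemize}
Since $\K$ is perfect, the ring of $q$-th roots of elements of $P$ is
\[
N=P^{1/q}=\K[x_1^{1/q},\dots,x_n^{1/q}].
\]
It is a free $P$-module, graded by non-negative rational numbers. We put
\[
t_j=f_j^{1/q}\qquad\text{and}\qquad N_j=N/(t_1,\dots,t_j)N,
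\]
so that $N_0=N$. Lemma \ref{lem:free}, applied to the polynomial ring $N$, shows that
\begin{equation}\label{eq:Nfree}
\text{$N_j$ is a free $\K[t_{j+1},\dots,t_n]$-module.}
\end{equation}
Each $N_j$ is regarded as a $P$-module through the inclusion $P\subset N$.

\begin{lem}\label{lem:tangent}
\begin{enumerate}
\item For $0\leq j\leq n$, one has $\rad_jN_j=0$.
\item Let $j\geq1$, and suppose that $\eta\in\Der(P,N_{j-1})$ vanishes on $\rad_{j-1}$ and on $f_j$. Then the composite $\bar\eta\colon P\to N_{j-1}\to N_j$ vanishes on $\rad_j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $g\in G_j$, take $q$-th roots in the relation $g^q\in(f_1,\dots,f_j)$. This gives $g\in(t_1,\dots,t_j)N$.

(2) By (1) and the Leibniz rule, it is enough to show that $\bar\eta(g)=0$ for $g\in G_j$. By (1) again, $\eta$ is a derivation of $P/\rad_{j-1}$ with values in the $P/\rad_{j-1}$-module $N_{j-1}$. We may thus apply it to \eqref{eq:differential}. As $\eta(f_j)=0$, we find
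\[
c\,t_j^{sq}\,\eta(g)=\sum_{l>j}\beta_l\,\eta(f_l)\qquad\text{in }N_{j-1}.
\]
Taking $q$-th roots in \eqref{eq:small} for $m=q$ gives
\[
\beta_l\in(t_1,\dots,t_{j-1},t_j^{\,sq+1})N.
\]
So the right-hand side above lies in $t_j^{\,sq+1}N_{j-1}$. By \eqref{eq:Nfree}, we can cancel $t_j^{sq}$, and we obtain $c\,\bar\eta(g)=0$ in $N_j$. Since $c$ is not divisible by $f_j$, it acts on $N_j$ as a nonzero element of $\K[t_{j+1},\dots,t_n]$. It follows from \eqref{eq:Nfree} that $\bar\eta(g)=0$.
\end{proof}

We can now state the assertion which is proved by induction along the ideals $\rad_j$. An ideal with an empty list of generators is understood to be zero.

\begin{prop}\label{prop:induction}
Let $0\leq j\leq n$. Let $\theta\in\Der(P,N_j)$ be homogeneous of rational degree at most zero, and suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\theta(\rad_j)=0$, and
\item $\theta(f_l)\in(f_{j+1},\dots,f_{l-1})N_j$ for every $l>j$.
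\end{enumerate}
Then $\theta\in(f_{j+1},\dots,f_n)\Der(P,N_j)$.
\end{prop}

\begin{proof}
We use descending induction on $j$. For $j=n$, condition (i) says that $\theta(\m)=0$, so $\theta=0$.

Let $1\leq j\leq n$ and assume the assertion for $j$. Let $\theta\in\Der(P,N_{j-1})$ be a derivation of degree $e\leq 0$ which satisfies (i) and (ii) for $j-1$. In particular,
\begin{equation}\label{eq:kills}
\theta(\rad_{j-1})=0\qquad\text{and}\qquad\theta(f_j)=0.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\theta\in(t_j^{\,a},f_{j+1},\dots,f_n)\Der(P,N_{j-1})\qquad\text{for }0\leq a\leq q.
\end{equation}
Since $t_j^{\,q}=f_j$, the case $a=q$ is the desired conclusion. The case $a=0$ is trivial. Suppose that \eqref{eq:claim} holds for some $a<q$, and write
\begin{equation}\label{eq:decomposition}
\theta=t_j^{\,a}\,\eta+\sum_{h>j}f_h\,\xi_h
\end{equation}
with homogeneous derivations $\eta,\xi_h\in\Der(P,N_{j-1})$ of degrees $e-ad_j/q$ and $e-d_h$, respectively. We shall verify that the reduction $\bar\eta\in\Der(P,N_j)$ of $\eta$ satisfies the hypotheses for $j$. Its degree is at most zero.

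We first examine the $\xi_h$. The element $\xi_h(x_i)$ has degree $w_i+e-d_h$, and $N_{j-1}$ vanishes in negative degrees. Hence $\xi_h(x_i)=0$ whenever $w_i<d_h$. By \eqref{eq:variables}, this implies
\begin{equation}\label{eq:xi}
\xi_h(f_l)=0\qquad\text{for }l\leq h.
\end{equation}
Moreover, $\rad_{j-1}$ is generated by polynomials in variables of degree less than $d_h$, and it annihilates $N_{j-1}$. Therefore $\xi_h(\rad_{j-1})=0$ as well.

Together with \eqref{eq:kills} and \eqref{eq:decomposition}, this shows that $t_j^{\,a}\eta$ vanishes on $\rad_{j-1}$ and on $f_j$. Multiplication by $t_j$ is injective on $N_{j-1}$, so the same is true of $\eta$. Lemma \ref{lem:tangent} (2) gives $\bar\eta(\rad_j)=0$, which is (i).

Next let $l>j$. By \eqref{eq:xi} and condition (ii) for $\theta$,
\[
t_j^{\,a}\,\eta(f_l)=\theta(f_l)-\sum_{j<h<l}f_h\,\xi_h(f_l)\ \in\ (t_j^{\,q},f_{j+1},\dots,f_{l-1})N_{j-1}.
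\]
By \eqref{eq:Nfree}, multiplication by $t_j$ is injective on $N_{j-1}/(f_{j+1},\dots,f_{l-1})N_{j-1}$. Hence
\[
\eta(f_l)\in(t_j^{\,q-a},f_{j+1},\dots,f_{l-1})N_{j-1}.
\]
Since $q-a\geq1$, we obtain $\bar\eta(f_l)\in(f_{j+1},\dots,f_{l-1})N_j$, which is (ii).

The induction hypothesis now applies to $\bar\eta$ and yields
\[
\eta\in(t_j,f_{j+1},\dots,f_n)\Der(P,N_{j-1}).
\]
Substituting this in \eqref{eq:decomposition}, we obtain \eqref{eq:claim} for $a+1$. This proves the claim and the proposition.
\end{proof}

\subsection{Passage to characteristic zero}

\begin{proof}[Proof of Theorem \ref{thm:triangular}]
Suppose first that $\K$ has characteristic $p>r$. The hypotheses and the conclusion are unaffected by a field extension, so we may assume that $\K$ is perfect. The composite $P\xrightarrow{\theta}P\subset N$ satisfies the hypotheses of Proposition \ref{prop:induction} for $j=0$. Hence $\theta(x_i)\in IN\cap P$ for every $i$. Since $N$ is a nonzero free $P$-module, $IN\cap P=I$.

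Now let $\K$ have characteristic zero, and suppose that $\theta(x_k)\notin I$ for some $k$. Choose $m$ such that $x_i^m\in I$ for all $i$. Let $\Lambda\subset\K$ be a finitely generated subring which contains $1/r!$, the coefficients of the $f_j$ and of the $\theta(x_i)$, and the coefficients of polynomials which exhibit the relations $x_i^m\in I$ and \eqref{eq:triangular}. Then
\[
A_\Lambda=\Lambda[x_1,\dots,x_n]/(f_1,\dots,f_n)
\]
is a finite $\Lambda$-module and $A_\Lambda\otimes_\Lambda\K=A$. After inverting a nonzero element of $\Lambda$, we may assume that $A_\Lambda$ is free of rank $r$ and that one coordinate of the class of $\theta(x_k)$ is a unit.

Reduce modulo a maximal ideal of $\Lambda$. The residue field is finite, and its characteristic is greater than $r$ because $r!$ is invertible. Over this field we obtain a graded Artinian complete intersection of dimension $r$ which satisfies \eqref{eq:minimal}, together with a derivation which satisfies \eqref{eq:triangular}. The class of $\theta(x_k)$ is still nonzero. This contradicts the first paragraph.
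\end{proof}

The next corollary is Yau's conjecture.

\begin{cor}\label{cor:Yau}
Let $F\in\C[x_1,\dots,x_n]$ be weighted homogeneous for positive weights, with an isolated critical point at the origin. Then the moduli algebra
\[
\C[x_1,\dots,x_n]/(F,\partial F/\partial x_1,\dots,\partial F/\partial x_n)
\]
has no nonzero derivation of negative weight.
\end{cor}

\begin{proof}
By Euler's formula, $F$ lies in the ideal generated by its $n$ partial derivatives. The moduli algebra is therefore a graded Artinian complete intersection, and Theorem \ref{thm:main} (1) applies.
\end{proof}

\section{Geometric consequences}\label{sect:geom}

\subsection{The Serre spectral sequence}

Theorem \ref{thm:Halperin} is the case $\K=\Q$ of the following result, by the description of $F_0$-spaces in Section \ref{sect:prelim}.

\begin{thm}\label{thm:collapse}
Let $X\to E\to B$ be a fibration over a path-connected space, with $\pi_1(B)$ acting trivially on $A=H^*(X;\K)$. Suppose that $A$ is a graded Artinian complete intersection concentrated in even degrees, and that the characteristic of $\K$ is zero or greater than $\dim_\K A$. Then the Serre spectral sequence with coefficients in $\K$ collapses at the $E_2$-term.
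\end{thm}

\begin{proof}
We give the usual argument; compare \cite{Meier}. Let $s\geq2$ and suppose that $E_s=E_2=H^*(B;\K)\otimes A$. The differential $d_s$ restricts to a derivation
\[
A^*\longrightarrow H^s(B;\K)\otimes A^{*-s+1}.
\]
Composing it with any linear functional on $H^s(B;\K)$ gives a derivation of $A$ of degree $1-s<0$. This derivation is zero by Theorem \ref{thm:main} (1). Thus $d_s$ vanishes on $A$. It also vanishes on $H^*(B;\K)$, so $d_s=0$ by multiplicativity. Induction on $s$ completes the proof.
\end{proof}

\begin{rem}
Results which were conditional on Halperin's conjecture now hold for all $F_0$-spaces. For example, consider a fibration $X\to E\to B$ of simply-connected spaces of finite type with $X$ an $F_0$-space. By Theorem \ref{thm:main} (1) and the theorem of Amann and Kapovitch \cite{AK}, the space $E$ is formal if and only if $B$ is formal.
\end{rem}

\subsection{Self-homotopy equivalences}

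Part (1) of Theorem \ref{thm:aut} follows from Theorem \ref{thm:main} (1) by Meier's computation \cite{Meier}, which we recall for completeness. Parts (2) and (3) use Theorem \ref{thm:main} (2).

\begin{proof}[Proof of Theorem \ref{thm:aut}]
Let $A=H^*(X;\Q)$ and let $\wedge V$ be the model \eqref{eq:model}.

(1) Sullivan's isomorphism \cite{Sullivan} and the quasi-isomorphism $\wedge V\to A$ give
\[
\pi_s(\aut X)\otimes\Q\cong H^{-s}(\Der(\wedge V))\cong H^{-s}(\Der(\wedge V,A))\qquad(s\geq1);
\]
see \cite[Sections 2 and 4.2]{KNWY}. Since $A$ is evenly graded, a derivation $\wedge V\to A$ of even degree vanishes on the $y_j$, and one of odd degree vanishes on the $x_i$. The complex $\Der(\wedge V,A)$ is thus a sum of two-term complexes. Up to sign, its differential from degree $-2k$ to degree $-2k+1$ is the Jacobian map
\[
J_k\colon\bigoplus_{i=1}^nA^{w_i-2k}\longrightarrow\bigoplus_{j=1}^nA^{d_j-2k},\qquad
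(a_i)_i\longmapsto\Bigl(\sum_{i}a_i\frac{\partial f_j}{\partial x_i}\Bigr)_j .
\]
The kernel of $J_k$ is the space of derivations of $A$ of degree $-2k$. It is zero for $k\geq1$ by Theorem \ref{thm:main} (1). Hence
\begin{equation}\label{eq:homotopy}
\pi_{2k}(\aut X)\otimes\Q=0\qquad\text{and}\qquad\dim\pi_{2k-1}(\aut X)\otimes\Q=\nu_k .
\end{equation}
The minimal model of the simply-connected space $B\aut X$ therefore has generators only in even degrees. Its differential must vanish, and (1) follows.

(2) A morphism $(\wedge V,d)\to(A,0)$ sends each $y_j$ to zero, so it is the same as a graded algebra endomorphism of $A$. It follows that taking cohomology identifies $\cE(X_\Q)$ with $G(\Q)$, where $G$ is the algebraic group of graded algebra automorphisms of $A$.

If $u\in G(\overline\Q)$ is unipotent, then $\log u$ is a nilpotent derivation of $A\otimes\overline\Q$ of degree zero. By Theorem \ref{thm:main} (2), we have $u=1$. So every element of $G$ is semisimple, and its identity component is a torus; see \cite[Corollary 11.5]{Borel}. The kernel of the representation of $G$ on the indecomposables $\m/\m^2$ consists of unipotent elements, and is therefore trivial. Thus the torus embeds in $GL_n$ and has dimension at most $n$.

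(3) By \cite[Section 10]{Sullivan}, the group $\cE(X)$ is finitely generated and the map $\cE(X)\to\cE(X_\Q)$ has finite kernel. By (2), the group $\cE(X)$ then has a subgroup of finite index which is finitely generated and finite-by-abelian. Such a group is virtually abelian. Finally, $\m/\m^2$ is dual to $\pi_{\mathrm{even}}(X)\otimes\Q$, and we have seen that $G$ acts faithfully on it. Hence the classes which act trivially on $\pi_{\mathrm{even}}(X)\otimes\Q$ form the finite kernel of $\cE(X)\to\cE(X_\Q)$.
\end{proof}

\subsection{The Cartan calculus on the free loop space}

Let $M$ be a simply-connected closed manifold of dimension $m$. We use two facts from \cite[Section 4]{KNWY}. First, the Lie derivative $\theta\mapsto L_\theta$ is a morphism of graded Lie algebras from $\pi_*(\aut M)\otimes\Q$ to $\Der(H^*(LM;\Q))$, and it preserves the Hodge decomposition. Second, the map $\Gamma_1$ of F\'elix and Thomas \cite{FT} gives an isomorphism
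\[
\pi_{i+1}(\aut M)\otimes\Q\cong H^{(1)}_{m+i}(LM)\qquad(i\geq1)
\]
onto the summand of Hodge weight one in the rational homology of $LM$.

\begin{cor}\label{cor:Cartan}
Suppose that $M$ is an $F_0$-space.
\begin{enumerate}
\item The Lie derivatives $L_\theta$ anticommute with one another and vanish on the summand $H^*(M;\Q)$ of $H^*(LM;\Q)$.
\item The group $H^{(1)}_{m+i}(LM)$ is zero for odd $i\geq1$. It has dimension $\nu_k$ for $i=2k-2$ with $k\geq2$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{eq:homotopy}, the Lie algebra $\pi_*(\aut M)\otimes\Q$ is concentrated in odd degrees. It is therefore abelian, and it acts trivially on the evenly graded space $H^*(M;\Q)$. This proves (1). Assertion (2) follows from \eqref{eq:homotopy} and the isomorphism above.
\end{proof}

\section{Examples}\label{sect:examples}

We begin with the numbers $\nu_k$ and then examine the hypotheses of the main theorems.

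\begin{ex}
For $\C P^2$, we have $w_1=2$ and $d_1=6$. Hence $\nu_1=0$ and $\nu_2=\nu_3=1$, in agreement with the derivations computed in \cite[Section 5]{KNWY}.

For the flag manifold $SU(3)/T^2$, we have $(w_1,w_2)=(2,2)$, $(d_1,d_2)=(4,6)$ and $(b_0,b_2,b_4,b_6)=(1,2,2,1)$. Every finite complex $X$ which is an $F_0$-space with these degrees therefore satisfies
\[
B\aut X\simeq_\Q K(\Q^2,2)\times K(\Q^3,4)\times K(\Q,6).
\]
\end{ex}

\begin{ex}
The bound on the characteristic in Theorem \ref{thm:collapse} is sharp. Consider the universal bundle with fibre $\C P^{p-1}$ over $BPU(p)$. Its total space is $BU(p-1)$, and the universal vector bundle over it restricts to the tangent bundle of the fibre, up to conjugation. So the generator $c_1$ of $H^2(BU(p-1);\Z)$ restricts to $p$ times a generator of $H^2(\C P^{p-1};\Z)$. The restriction map is thus not surjective modulo $p$, and the spectral sequence with coefficients in $\F_p$ does not collapse. Here $\dim H^*(\C P^{p-1};\F_p)=p$.
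\end{ex}

\begin{ex}
The complete intersection hypothesis cannot be weakened to Poincar\'e duality. The cohomology of $(S^2\times S^8)\,\#\,(S^4\times S^6)$ has a basis $1,a_2,a_4,a_6,a_8,\omega$, indexed by degree, in which the only nonzero products of classes of positive degree are $a_2a_8=a_4a_6=\omega$. The assignment $a_4\mapsto a_2$, $a_8\mapsto-a_6$, with the other basis elements sent to zero, is a derivation of degree $-2$.
\end{ex}

\begin{ex}
In Theorem \ref{thm:aut} (3), the group $\cE(X)$ need not be finite. Let $X=(S^2\vee S^2)\cup e^4$, where the attaching map corresponds to the form $x^2-2y^2$. The rational cohomology of $X$ is a complete intersection on two generators of degree $2$, so $X$ is an $F_0$-space. Every element of $GL_2(\Z)$ which fixes the attaching map extends to a self-equivalence of $X$. Pell's equation shows that there are infinitely many such elements.
\end{ex}

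We close with a question. Let $\sigma=\sum_jd_j-\sum_iw_i$ be the top degree of a graded Artinian complete intersection $A$. Since $\Der(A)=\Hom_A(\Omega_A,A)$ and $A$ satisfies Poincar\'e duality, Theorem \ref{thm:main} (1) is equivalent to the vanishing of $\Omega_A$ in degrees greater than $\sigma$. For the cohomology of an $F_0$-manifold, this is the vanishing statement in Corollary \ref{cor:Cartan} (2). Our argument does not treat the corresponding statement for higher Hodge weights.

\begin{prob}
In characteristic zero, does $\bigwedge^s_A\Omega_A$ vanish in degrees greater than $\sigma$ for every $s\geq2$?
\end{prob}

\end{document}
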